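\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amscd}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\title[Cross sections and multidimensional continued fractions]{Cross sections and the non-optimality of multidimensional continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, under Lagarias's ergodic hypotheses, no memoryless continued fraction algorithm of dimension $d\ge 2$ with convex branches attains Dirichlet's exponent $1+1/d$. The convergents of almost every point include only finitely many of its best approximations. If the second Lyapunov exponent is negative, then the whole Lyapunov spectrum is simple. No Markov property is assumed, and convexity can be replaced by a mild condition on the boundaries of the branches.
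\end{abstract}

\maketitle

\section{Introduction}

A \emph{memoryless} continued fraction algorithm of dimension $d$ is a self-map $T(x)=A(x)^{-1}x$ of a subset of $\PP(\R^{d+1})$, where $A$ takes values in $\GL_{d+1}(\Z)$. The algorithms of Jacobi--Perron, Brun and Selmer are examples. The \emph{convergents} of $x$ are the columns of the matrices
\[
B_m(x)=A(x)A(Tx)\cdots A(T^{m-1}x).
\]
Let $\lambda_1\ge\dots\ge\lambda_{d+1}$ be the Lyapunov exponents of these products. Lagarias \cite{La93} showed that, under natural ergodic hypotheses, the convergents approximate almost every $x$ with uniform exponent $1-\lambda_2/\lambda_1$. The $\lambda_i$ have sum zero, so
\begin{equation}\label{e:dirichlet}
1-\lambda_2/\lambda_1\le 1+1/d,
\end{equation}
with equality exactly when $\lambda_2=\dots=\lambda_{d+1}$. The right side is Dirichlet's exponent. Equality is automatic when $d=1$. For $d\ge2$ it has been expected since Lagarias's work that the inequality is always strict; see the introduction of \cite{BST}. This has been verified for individual algorithms. Here we prove it in general, subject to one condition on the shape of the branches.

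We call an algorithm \emph{tame} if it satisfies conditions (A1)--(A4) of Subsection~\ref{ss:algorithms}. The first three hold for every algorithm in Lagarias's class. The fourth says that the sets on which $A$ is constant have small boundaries; it holds when these sets are convex.

\begin{Thm}\label{t:main}
Let $d\ge2$. Every tame algorithm satisfies $\lambda_2>\lambda_{d+1}$, so that the inequality \eqref{e:dirichlet} is strict. If moreover $\lambda_2<0$, then $\lambda_1>\lambda_2>\dots>\lambda_{d+1}$.
\end{Thm}

The uniform exponent describes the worst convergents, and by itself leaves room for occasional very good ones. These do not occur. Call an algorithm \emph{positive} if its matrices have nonnegative entries and, on a set of positive invariant measure, some $B_m$ has only positive entries.

\begin{Thm}\label{t:convergents}
Consider a tame positive algorithm with $d\ge2$. For almost every $x=[1:\alpha]$ and every $j$, the $j$th column $(q_m,p_m)\in\Z\times\Z^d$ of $B_m(x)$ satisfies
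\[
\lim_{m\to\infty}\frac{\log|q_m\alpha-p_m|}{\log q_m}=\frac{\lambda_2}{\lambda_1}>-\frac1d\,.
\]
In particular, for any norm, only finitely many best approximations of $\alpha$ are convergents.
\end{Thm}

Theorem~\ref{t:main} follows from a description of the spectrum in which the only source of repeated exponents is a rational invariant subspace. The slow hyperplane mentioned here is defined in Subsection~\ref{ss:exponents}.

\begin{Thm}\label{t:structure}
For every tame algorithm there is an integer $k$, with $2\le k\le d+1$, such that the exponents, counted with multiplicity, split into two lists, each of sum zero. The first list contains $\lambda_1$ and consists of $k$ distinct numbers.

If $k<d+1$, then the matrices of an induced map of $T$ preserve a rational subspace of dimension $d+1-k$, which carries the second list. In that case the slow hyperplane almost surely contains a nonzero integer vector.
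\end{Thm}

\bigskip
Arnoux and Schmidt \cite{AS} realized the $\alpha$-continued fractions as factors of cross sections for the geodesic flow on the modular surface. They write down a section in algebraic coordinates in which Haar measure is Lebesgue measure. They then compare two entropies to show that their map misses no return of the flow. One step of our proof adapts this comparison, in the higher-dimensional coordinates of Arnoux and Nogueira \cite{AN}. We build a section over a small ball $U$, together with a family of branches that each map onto $U$. A comparison of entropies shows that these branches leave no gap in $U$, and that the measure is Lebesgue along the fibers of the section. The semigroup generated by the branches therefore has a limit set with interior, and this nearly determines its Zariski closure.\\

Simplicity of the spectrum was proved for the Jacobi--Perron algorithm by Broise-Alamichel and Guivarc'h \cite{BG}. Avila and Viana \cite{AV} proved it for the symplectic part of the Rauzy--Veech--Zorich cocycle. They did so through a general criterion, in the line of Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM}, which we use below. The work closest to ours is that of Fougeron and Skripchenko \cite{FS}. They prove simplicity, and hence non-optimality, for the two-dimensional Selmer and triangle algorithms; see also Herrera Torres \cite{HT}. These arguments start from a Markov partition and examine the particular matrices of the algorithm. Neither is needed here. For the sign of $\lambda_2$ see \cite{Ha,BST}, and for a survey see \cite{BDK}. Algorithms with memory behave differently: lattice reduction along a diagonal flow does reach Dirichlet's exponent \cite{La94}.

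Three further ideas in the proof are borrowed. That an equality of entropies identifies conditional measures goes back to Ledrappier \cite{Le}. Our choice of $U$ is a version of the nice sets of Rivera-Letelier \cite{RL}, and the resulting induced map is of the kind constructed by Pinheiro \cite{Pi}. That attracting points of proximal elements lie on a closed orbit is familiar from Benoist's study of limit sets \cite{Be}.

We do not know whether the condition on boundaries can be removed; see Subsection~\ref{ss:wild}.

\section{Background}

Throughout, $n=d+1$ and $\PP=\PP(\R^n)$. Norms are Euclidean. The distance between the lines spanned by unit vectors $v,v'$ is $|v\wedge v'|$, and $\Leb$ is the rotation invariant probability measure on $\PP$. A matrix $\gamma\in\GL_n(\Z)$ satisfies $\|\gamma\|\ge1$ and $\|\gamma^{-1}\|\le\|\gamma\|^d$. Its Jacobian on $\PP$, at the line of a unit vector $v$, is $|\gamma v|^{-n}$.

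\subsection{Memoryless algorithms}\label{ss:algorithms}
Let $X\subset\PP$ and $A:X\to\GL_n(\Z)$ be Borel, and suppose that $Tx=A(x)^{-1}x$ maps $X$ to itself. Put $X_\gamma=\{x: A(x)=\gamma\}$ and
\[
b(x)=\dist(x,\PP\setminus X_{A(x)}).
\]
The algorithm is \emph{tame} if the following hold.
\begin{itemize}
\item[(A1)] $T$ preserves an ergodic probability measure $\nu=\rho\,\Leb$.
\item[(A2)] $\log\|A\|$ is $\nu$-integrable.
\item[(A3)] The Lyapunov exponents of the cocycle $B_m^{\top}$ satisfy $\lambda_1>\lambda_2$, and the restriction of $B_m(x)^\top$ to $x^\perp$ has growth rate at most $\lambda_2$ for almost every $x$.
\item[(A4)] There are $K,a>0$ such that, for all $\gamma$ and all $\delta>0$,
\[
\Leb\{x\in X_\gamma: b(x)<\delta\}\le K\|\gamma\|^K\delta^a .
\]
\end{itemize}
``Almost every'' refers to $\nu$. Nothing is assumed about the regularity of the density $\rho$.

Conditions (A1) and (A2) are among Lagarias's hypotheses. Condition (A3) expresses that the algorithm converges to $x$, and is a consequence of those hypotheses; see \cite[Theorem~4.1]{La93} and \cite[Section~3]{BST}. Condition (A4) holds if each $X_\gamma$ is a convex subset of the positive simplex, or a union of polynomially many (in $\|\gamma\|$) such sets. It also holds if there are finitely many branches, with boundaries of upper box dimension less than $d$.

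\subsection{Exponents and the natural extension}\label{ss:exponents}
Let $(\widehat X,\widehat\nu,\widehat T)$ be the natural extension of $T$. Its points are the two-sided orbits $\hat x=(x_m)_{m\in\Z}$. Set
\[
C_m(\hat x)=A(x_{-m})\cdots A(x_{-1}),
\]
so that $C_mx_0=x_{-m}$. This is a cocycle over $\widehat T^{-1}$, again with exponents $\lambda_i$. The vectors whose growth rate under $C_m$ is less than $\lambda_1$ form the \emph{slow hyperplane} of $\hat x$. Note that $\lambda_1>0$, since $\lambda_1>\lambda_2$ and the exponents have sum zero.

\begin{Lem}\label{l:transverse}
Almost surely, the line $x_0$ is not in the slow hyperplane.
\end{Lem}

\begin{proof}
Let $e^{f(x)}$ be the factor by which $A(x)$ stretches the line $Tx$. Since $|\det A|=1$, the map $A(x)^\top:x^\perp\to(Tx)^\perp$ multiplies volume by $e^{-f(x)}$. By (A3), the exponents on $x^\perp$ are $\lambda_2,\dots,\lambda_n$, whose sum is $-\lambda_1$. Hence $\int f\,d\nu=\lambda_1$. Now $C_m$ stretches $x_0$ by $\exp\sum_{i=1}^mf(x_{-i})$, and the ergodic theorem applies.
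\end{proof}

\subsection{Two results on groups of matrices}
The first is the simplicity criterion of Avila and Viana. We write $[u]$ for the cylinder of a finite word $u$.

\begin{Thm}[{\cite[Theorem~7.1]{AV}}]\label{t:AV}
Let $\W$ be a finite or countable alphabet. Let $\mu$ be a shift invariant probability measure on $\W^{\N}$ that gives positive mass to each letter and satisfies, for some $K$ and all words $u,u'$,
\begin{equation}\label{e:product}
K^{-1}\mu[u]\,\mu[u']\le\mu[uu']\le K\mu[u]\,\mu[u'].
\end{equation}
Let $G$ be $\SL_k(\R)$ or, for $k$ even, $\Sp_k(\R)$. Let $M_w\in G$, $w\in\W$, satisfy $\sum_w\mu[w]\log\|M_w\|<\infty$ and generate a Zariski dense semigroup. Then the $k$ Lyapunov exponents of $M_{w_{i-1}}\cdots M_{w_0}$ are distinct.
\end{Thm}

In \cite{AV} the semigroup is assumed to be \emph{pinching} and \emph{twisting}. Both properties follow from Zariski density. For pinching, take the powers of an element whose eigenvalues have distinct moduli; such an element exists by \cite{GM}, see \cite[Theorem~6.36]{BQ}. Twisting asks for an element satisfying finitely many transversality conditions on (isotropic) Grassmannians. Each of these defines a nonempty Zariski open subset of the connected group $G$.

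The second result belongs to the classification of transitive actions; see \cite{On}.

\begin{Thm}\label{t:transitive}
Let $k\ge2$. A connected algebraic subgroup of $\SL_k(\C)$ that acts transitively on $\PP(\C^k)$ is either $\SL_k(\C)$ or the stabilizer of a symplectic form.
\end{Thm}

\section{The transverse measure as a Lebesgue measure}\label{s:lebesgue}

Following \cite{AN}, consider the quadric $\{(v,y)\in\R^n\times\R^n: y\cdot v=1\}$. It carries two commuting actions, a flow and an action of $\GL_n(\Z)$:
\[
\varphi_t(v,y)=(e^tv,e^{-t}y),\qquad \gamma\,(v,y)=(\gamma v,(\gamma^{\top})^{-1}y).
\]
For $n=2$ the quadric is $\SL_2(\R)$ and $\varphi_t$ is, up to speed, the geodesic flow. In this section we describe a transversal to the flow and the natural measures on its fibers.

\smallskip\noindent{\bf Notation.}
Fix a unit vector $z$, and identify the affine hyperplane $\{v:z\cdot v=1\}$ with its image in $\PP$. Let $U\subset D$ be open balls in this hyperplane, centered at $z$, whose radii have ratio at most $2/3$. Put
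\[
D^*=\{y\ne0: y\cdot v\ge0\text{ for all }v\in D\},\qquad
\Sigma=\{(v,y)\in U\times D^*: y\cdot v=1\}.
\]
Let $\mathcal S$ be the semigroup of those $B\in\GL_n(\Z)$ that map $D$ into the cone $\R_+U$. Then $z\in D^*$, and $B^\top D^*\subset D^*$ for $B\in\mathcal S$. We write $BU$ for the projective image of $U$.

\bigskip
For $y\in D^*$, let $V(y)$ be the volume of the truncated cone $\{sv: v\in U,\ 0<s\,y\cdot v\le1\}$. Let $\ell_y$ be the projection to $U$ of normalized Lebesgue measure on this cone. Explicitly,
\[
d\ell_y=\frac{dv}{n\,V(y)\,(y\cdot v)^n}\,.
\]
In particular $\ell_z$ is normalized Lebesgue measure on $U$. When $v=(1,\alpha)$ and $y=(1,\beta)$, the density is proportional to $(1+\alpha\cdot\beta)^{-n}$. For $n=2$ this is the density used in \cite{AS}.

\begin{Lem}\label{l:volumes}
Let $y\in D^*$ and $B\in\mathcal S$.
\begin{enumerate}
\item For $v,v'\in U$ we have $0<y\cdot v\le5\,y\cdot v'$. Hence $5^{-n}\ell_z\le\ell_y\le5^n\ell_z$, and $\log V(y)$ is bounded as $(v,y)$ ranges over $\Sigma$.
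\item For every Borel set $Y\subset U$ we have $\ell_y(BY)=\ell_y(BU)\,\ell_{B^\top y}(Y)$.
\item If $(v,y)\in\Sigma$ and $v\in BU$, then there is a unique $t$ for which $(v',y')=\varphi_t(B^{-1}(v,y))$ lies in $\Sigma$, and
\begin{equation}\label{e:coboundary}
-\log\ell_y(BU)=nt+\log V(y)-\log V(y').
\end{equation}
\item $\|B\|\le K|Bz|$, with $K$ independent of $B$.
\end{enumerate}
\end{Lem}

\begin{proof}
A nonzero affine function that is nonnegative on $D$ is positive at $z$. On $U$ it lies between $1/3$ and $5/3$ times its value at $z$. This gives (1).

The matrix $B$ preserves volume. It sends the cone over $Y$ truncated by $B^\top y$ to the cone over $BY$ truncated by $y$. This gives (2), as well as $\ell_y(BU)=V(B^\top y)/V(y)$.

In (3), $t$ is determined by $z\cdot e^tB^{-1}v=1$. Then $B^\top y=e^ty'$, and $V$ is homogeneous of degree $-n$.

Finally, on the cone $\R_+U$ the norm is comparable to the product with $z$. By (1) applied to $B^\top z$, the ratio $|Bv|/|Bz|$ is therefore bounded for $v\in U$. As $U$ is open in the hyperplane, (4) follows.
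\end{proof}

The elements of $\mathcal S$ contract Hilbert metrics uniformly, so Birkhoff's form of the Perron--Frobenius theorem \cite{Bi} gives the following.

\begin{Lem}\label{l:birkhoff}
For any sequence $M_1,M_2,\dots$ in $\mathcal S$, the nested cones $M_1^\top\cdots M_i^\top D^*$ intersect in a single ray. Each $B\in\mathcal S$ has a simple positive eigenvalue that exceeds all the others in modulus, with a right eigenvector $v_B\in U$ and a left eigenvector $y_B\in D^*$.
\end{Lem}

\section{The cross section}

We now fix a tame algorithm and choose $z$, $U$ and $D$ to suit it.

\subsection{Inverse branches along a typical past}
The first step is to see that backward orbits do not approach the discontinuities of $T$ quickly. The density $\rho$ may be unbounded, but its invariance is enough.

\begin{Lem}\label{l:boundary}
For almost every $\hat x$ and every $\varepsilon>0$ we have $\inf_{m\ge1}e^{\varepsilon m}\,b(x_{-m})>0$.
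\end{Lem}

\begin{proof}
If $Y\subset X_\gamma$, then $\nu(Y)\le\nu(TY)$ by invariance. The Jacobian of $T$ on $X_\gamma$ is at most $\|\gamma\|^n$. Hence
\[
g:=\log\rho-\log\rho\circ T\le n\log\|A\|\quad\text{almost everywhere},
\]
and the positive part of $g$ is integrable. By the ergodic theorem,
\[
\frac1m\big(\log\rho(x_{-m})-\log\rho(x_0)\big)=\frac1m\sum_{i=1}^mg(x_{-i})
\]
converges almost surely in $[-\infty,\infty)$. The left side tends to zero in probability, so the limit is zero. Also $\frac1m\log\|A(x_{-m})\|\to0$, by (A2).

At most $(3R)^{n^2}$ integer matrices have norm at most $R\ge1$. Thus (A4) gives, for $\eta>0$,
\[
\nu\{\rho\le e^{\eta m},\ \|A\|\le e^{\eta m},\ b<e^{-\varepsilon m}\}\le 3^{n^2}K\,e^{(1+K+n^2)\eta m-a\varepsilon m}.
\]
This is summable in $m$ when $\eta$ is small. By the Borel--Cantelli lemma, $b(x_{-m})\ge e^{-\varepsilon m}$ for all large $m$. Finally, $b>0$ almost everywhere, again by (A4).
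\end{proof}

Put $\kappa=(\lambda_1-\lambda_2)/2$.

\begin{Lem}\label{l:balls}
For almost every $\hat x$ there is an integer $N$ with the following property. For all $m\ge1$, the map $C_m$ is $Ne^{-\kappa m}$-Lipschitz on the open ball of radius $1/N$ about $x_0$, and sends this ball into $X_{A(x_{-m})}$.
\end{Lem}

\begin{proof}
By Oseledets' theorem, the direction most expanded by $C_m$ converges to the normal of the slow hyperplane. By Lemma~\ref{l:transverse}, there is thus $c>0$ such that $|C_mv|\ge c\|C_m\|$ for all $m$ and all unit vectors $v$ whose lines lie in some fixed ball about $x_0$. For two such vectors,
\[
\dist(C_mv,C_mv')=\frac{|C_mv\wedge C_mv'|}{|C_mv|\,|C_mv'|}\le\frac{\|\wedge^2C_m\|}{c^2\|C_m\|^2}\,\dist(v,v').
\]
The last fraction is $O(e^{-\kappa m})$. Apply Lemma~\ref{l:boundary} with $\varepsilon=\kappa$, and shrink the ball.
\end{proof}

\begin{Prop}\label{p:nice}
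There are balls $U\subset D$ as in Section~\ref{s:lebesgue}, and a set $E\subset\widehat X$ of positive measure, such that every $\hat x\in E$ has $x_0\in U$ and satisfies, for all $m\ge1$:
\begin{enumerate}
\item $C_mD\subset X_{A(x_{-m})}$;
\item either $C_mD\cap U=\emptyset$, or $C_mD\subset U$ and $C_m$ is $\frac1{12}$-Lipschitz on $D$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose $N$ so that the conclusion of Lemma~\ref{l:balls} holds with this $N$ on a set of positive measure. Choose $m_0$ with $\sum_{m\ge m_0}6Ne^{-\kappa m}\le1/2$. Periodic points of $T$ form a null set, as $\nu$ is ergodic and has no atoms. So on a subset of positive measure we have $\dist(x_{-m},x_0)\ge s$ for $1\le m<m_0$, with a fixed $s>0$.

Take $r<1/100$ with $4r(N+1)<\min(s,1)$. Then take $z$ so that $\dist(x_0,z)<r$ on a further subset $E_1$ of positive measure. Let $D$ be the ball of radius $3r$ about $z$. For $\hat x\in E_1$, the ball $D$ lies within distance $4r<1/N$ of $x_0$, which gives (1). For $m<m_0$, the set $C_mD$ lies within $4rN$ of $x_{-m}$, and so misses $D$.

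For $m\ge m_0$, the map $C_m$ is $\frac1{12}$-Lipschitz on $D$. The distances from $z$ to the points of $C_mD$ lie in an interval $I_m(\hat x)$ of length at most $6rNe^{-\kappa m}$. These lengths add up to at most $r/2$. By Fubini's theorem, there is $u\in(r,2r)$ for which the set
\[
E=\{\hat x\in E_1: u\notin I_m(\hat x)\text{ for all }m\ge m_0\}
\]
has positive measure. Let $U$ be the ball of radius $u$ about $z$. Then (2) holds. In the affine hyperplane, $U$ and $D$ are Euclidean balls whose radii have ratio at most $u/(3r)<2/3$.
\end{proof}

\subsection{Definition and main result}
For a word $w=(\gamma_1,\dots,\gamma_m)$ of matrices, put $|w|=m$ and $B_w=\gamma_1\cdots\gamma_m$. Call $w$ \emph{good} if it equals $(A(x_{-m}),\dots,A(x_{-1}))$ for some $\hat x\in E$, and $B_wD\subset U$. Call a good word \emph{prime} if it is not the concatenation of two good words. Let $\W$ be the set of prime words.

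If $w$ is good, then by Proposition~\ref{p:nice}(1) every point of $B_wD$ has an itinerary beginning with $w$. Since $D$ is connected, one of $\pm B_w$ lies in $\mathcal S$. From now on $B_w$ denotes that one. This choice of sign affects neither exponents nor projective actions.

We show in Lemma~\ref{l:disjoint} that the sets $B_wU$, $w\in\W$, are disjoint. For $v\in B_wU$ we can then define
\[
Fv=T^{|w|}v,\qquad \Phi(v,y)=\varphi_t\big(B_w^{-1}(v,y)\big)\in\Sigma,
\]
where the \emph{return time} $t=t(v)$ is that of Lemma~\ref{l:volumes}(3). Thus $F$ maps each $B_wU$ onto $U$, and $F$ is the first coordinate of $\Phi$. The following is proved in Section~\ref{s:first}.

\begin{Thm}\label{t:section}
There is a set $\widehat\Sigma\subset\widehat X$ of positive measure with the following properties.
\begin{enumerate}
\item For $\hat x\in\widehat\Sigma$ there is $w\in\W$ with $x_0\in B_wU$, and the first return map $\widehat F$ to $\widehat\Sigma$ is given by $\widehat F\hat x=\widehat T^{|w|}\hat x$. Let $(w_i)_{i\in\Z}$ be the prime words read in this way along the $\widehat F$-orbit of $\hat x$.
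\item There is a map $\pi(\hat x)=(x_0,y)$, in which the direction of $y$ depends only on $(w_i)_{i<0}$, such that the following diagram commutes.
\[
\begin{CD}
\widehat\Sigma @>\widehat F>>\widehat\Sigma\\
@V\pi VV @VV\pi V\\
\Sigma @>\Phi>>\Sigma
\end{CD}
\]
\item The sets $B_wU$, $w\in\W$, cover $U$ up to a Lebesgue null set. Under the normalized restriction of $\widehat\nu$ to $\widehat\Sigma$, the conditional law of $x_0$ given $(w_i)_{i<0}$ is $\ell_y$.
\end{enumerate}
\end{Thm}

\section{First return map}\label{s:first}

\subsection{Branches are disjoint}

\begin{Lem}\label{l:disjoint}
The sets $B_wU$, $w\in\W$, are pairwise disjoint. Every good word is a concatenation of prime words in exactly one way.
\end{Lem}

\begin{proof}
Suppose that $w\ne w'$ are prime, that $|w'|\le|w|$, and that $B_wU$ meets $B_{w'}U$. Both words begin the itinerary of a common point, so $w=w'w''$ with $w''$ nonempty. Cancelling $B_{w'}$, we see that $B_{w''}U$ meets $U$. But $w''$ is a final segment of $w$, and so is also read from the past of a point of $E$. By Proposition~\ref{p:nice}(2) it is good. This contradicts the primality of $w$.

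A factorization into primes exists by induction on the length. If $w'$ is the first factor of $w$, then $B_wU\subset B_{w'}U$. By disjointness this determines $w'$, and uniqueness follows by induction.
\end{proof}

\subsection{The map $F$ is given by a first return}
Almost every $\widehat T$-orbit visits $E$ infinitely often in both directions. Let $m<m'$ be consecutive times of visit, and let $w=(A(x_m),\dots,A(x_{m'-1}))$. Since $B_w$ sends $x_{m'}\in U$ to $x_m\in U$, Proposition~\ref{p:nice}(2) shows that $w$ is good. Factor it into primes, and \emph{mark} the times at which the factors begin. Let $\widehat\Sigma$ be the set of $\hat x$ for which the time $0$ is marked.

This set contains $E$, up to a null set. The marking commutes with $\widehat T$, so the returns to $\widehat\Sigma$ are exactly the marked times. The orbit is in $U$ at each marked time, because the remaining factors map $x_{m'}$ into $U$. This proves Theorem~\ref{t:section}(1).

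By Lemma~\ref{l:birkhoff}, the cones $B_{w_{-1}}^\top\cdots B_{w_{-i}}^\top D^*$ shrink to a ray. Let $y$ be the point of this ray with $y\cdot x_0=1$, where $x_0$ is regarded as a vector of $U$. Applying $\widehat F$ multiplies the ray by $B_{w_0}^\top$. This proves Theorem~\ref{t:section}(2).

Let $\widehat\mu$ be the normalized restriction of $\widehat\nu$ to $\widehat\Sigma$, and let $\mu$ be the law of $x_0$ under $\widehat\mu$. Then $\mu$ is $F$-invariant and ergodic. It is absolutely continuous, since $\mu\le\nu/\widehat\nu(\widehat\Sigma)$. Kac's formula gives
\begin{equation}\label{e:kac}
\int\log\|B_{w_0}\|\,d\mu\le\frac1{\widehat\nu(\widehat\Sigma)}\int\log\|A\|\,d\nu<\infty .
\end{equation}
The products $B_{w_0}\cdots B_{w_{i-1}}$ have exponents $\lambda_j/\widehat\nu(\widehat\Sigma)$. Since $|t|\le d\log\|B_{w_0}\|+O(1)$, the mean return time $\bar t=\int t\,d\mu$ is finite.

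\subsection{No branch is missing}
We prove Theorem~\ref{t:section}(3) by comparing the entropy $h$ of the stationary process $(w_i)$ with $n\bar t$.

Let $Z_i=B_{w_0}\cdots B_{w_{i-1}}U$ be the cylinder of rank $i$ containing $x_0$. By Lemma~\ref{l:volumes},
\[
-\log\ell_z(Z_i)=n\sum_{j=0}^{i-1}t(F^jx_0)+O(1).
\]
The sets $B_wU$ are disjoint, so Gibbs' inequality bounds the entropy of $w_0$ by $-\int\log\ell_z(Z_1)\,d\mu$, which is finite. Thus the Shannon--McMillan--Breiman and ergodic theorems give, almost surely,
\[
-\tfrac1i\log\mu(Z_i)\to h,\qquad-\tfrac1i\log\ell_z(Z_i)\to n\bar t .
\]
The cylinders $Z$ of rank $i$ with $\mu(Z)>i\,\ell_z(Z)$ have total $\ell_z$-measure at most $1/i$. By absolute continuity, their total $\mu$-measure tends to zero. Hence
\begin{equation}\label{e:entropy}
h\ge n\bar t .
\end{equation}

Now let $p(w)$ be the conditional probability that $w_0=w$ given $(w_i)_{i<0}$, and put $q(w)=\ell_y(B_wU)$. Both are functions of $(w_i)_{i<0}$, and $\sum_wq(w)\le1$. We have
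\[
h=-\int\log p(w_0)\,d\widehat\mu,\qquad n\bar t=-\int\log q(w_0)\,d\widehat\mu .
\]
The second equality comes from \eqref{e:coboundary}, in which the bounded terms $\log V$ cancel on integration. Gibbs' inequality, applied for each past, gives $h\le n\bar t$, with equality only if $p=q$ almost surely. By \eqref{e:entropy} equality does hold.

In particular $\sum_w\ell_y(B_wU)=1$, so the branches cover $U$ up to a null set. By stationarity and Lemma~\ref{l:volumes}(2), the conditional probability of any cylinder, given $(w_i)_{i<0}$, equals its $\ell_y$-measure. Cylinders of rank $i$ have diameter at most $12^{-i}$. So the conditional law of $x_0$ is $\ell_y$, and Theorem~\ref{t:section} is proved. \qed

\medskip
Together with Lemma~\ref{l:volumes}, this yields
\begin{equation}\label{e:bounded}
5^{-n}\ell_z\le\mu\le5^n\ell_z .
\end{equation}
By the same lemma, $\mu$ satisfies \eqref{e:product} as a measure on $\W^\N$, and it gives positive mass to every letter.

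\section{Exponents and convergents}

\subsection{The Zariski closure}
Let $S\subset\mathcal S$ be the semigroup generated by the $B_w$, $w\in\W$. Its Zariski closure $H$ in $\GL_n(\C)$ is a group. Let $H^\circ$ be the identity component of $H$, and let $\iota$ be its index.

For $B\in S$, the eigenvector $v_B$ lies in the cylinder $BU$. The cylinders of each rank cover almost all of $U$, and their diameters tend to zero. Hence
\begin{equation}\label{e:dense}
\{v_B:B\in S\}\ \text{ is dense in }U.
\end{equation}

\begin{Prop}\label{p:closure}
There is an $H$-invariant subspace $L\subsetneq\C^n$, defined over $\Q$, on which every $y_B$, $B\in S$, vanishes, and which has the following property. If $k=n-\dim L$, then $k\ge2$, and the image of $H^\circ$ in $\GL(\C^n/L)$ is either the special linear group or the stabilizer of a rational symplectic form.
\end{Prop}

\begin{proof}
For $B\in S$, the powers $B^{\iota j}$ lie in $H^\circ$. Suitably normalized, they converge to the rank one matrix $v_By_B^\top$. This matrix therefore preserves every $H^\circ$-invariant subspace.

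Let $L'$ be a proper $H^\circ$-invariant subspace. By \eqref{e:dense} there is $B'\in S$ with $v_{B'}\notin L'$. For any $B\in S$, the matrix
\[
v_{B'}y_{B'}^\top\,v_By_B^\top=(y_{B'}\cdot v_B)\,v_{B'}y_B^\top
\]
preserves $L'$, and $y_{B'}\cdot v_B>0$. Hence $y_B$ vanishes on $L'$.

It follows that the sum $L$ of all proper $H^\circ$-invariant subspaces is killed by every $y_B$. So $L$ is proper, and $H^\circ$ acts irreducibly on $\C^n/L$. Since $H^\circ$ is normal in $H$, the group $H$ preserves $L$. Since $S$ consists of rational matrices, every field automorphism of $\C$ preserves $H^\circ$, and hence $L$. Thus $L$ is defined over $\Q$.

The elements of $S$ preserve the lattices $L\cap\Z^n$ and $\Z^n/(L\cap\Z^n)$. They therefore have determinant $\pm1$ on both $L$ and $\C^n/L$, and $H^\circ$ has determinant $1$ on $\C^n/L$. Each $B\in S$ has an eigenvalue larger than $1$ on the quotient, with left eigenvector $y_B$. So $k\ge2$.

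Let $\mathcal O$ be a closed orbit of $H^\circ$ in $\PP(\C^n/L)$. By irreducibility it lies in no hyperplane. Given $B\in S$, choose a point of $\mathcal O$ at which $y_B$ does not vanish. Its images under $B^{\iota j}$ converge to the class of $v_B$, which therefore belongs to $\mathcal O$. By \eqref{e:dense} these classes are Zariski dense, so $\mathcal O=\PP(\C^n/L)$. Now apply Theorem~\ref{t:transitive}. In the symplectic case the invariant form is unique up to a scalar, and so can be taken rational.
\end{proof}

\subsection{The spectrum}

\begin{proof}[Proof of Theorem~\ref{t:structure}]
We work with the products $B_{w_0}\cdots B_{w_{i-1}}$, and ignore the common positive factor that relates their exponents to the $\lambda_j$. The spectrum is the union of the spectrum on $\C^n/L$ and the spectrum on $L$. These are our two lists. Each has sum zero, since the determinants are $\pm1$.

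Some functional in $D^*$ vanishes on $L$. So on the cone $\R_+U$ the norm of a vector is comparable to the norm of its class modulo $L$. By Lemma~\ref{l:volumes}(4), the norm of $B\in S$ is then comparable to its norm on the quotient. Thus $\lambda_1$ belongs to the first list.

To see that the first list has no repetition, we pass to $H^\circ$. The map
\[
(x,\xi)\mapsto(Fx,\xi B_{w_0})
\]
on $U\times H/H^\circ$ preserves the product of $\mu$ with counting measure. Its first return map to $U\times\{H^\circ\}$ thus preserves $\mu$. The branches of this return map are indexed by the words in $\W$ whose product lies in $H^\circ$, while that of no proper nonempty prefix does. We take these words as a new alphabet.

The bound \eqref{e:product} persists, and integrability follows from \eqref{e:kac} and Kac's formula. The exponents are again multiplied by a common positive factor. The new matrices generate $S\cap H^\circ$, which is Zariski dense in $H^\circ$. By Proposition~\ref{p:closure}, Theorem~\ref{t:AV} applies to the transposes of their actions on the quotient. So the $k$ exponents of the first list are distinct.

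Finally, suppose that $k<n$. As $\lambda_1$ is simple, the exponents on $L$ are at most $\lambda_2$. For almost every $\hat x\in\widehat\Sigma$, the matrices $C_m$ at the marked times are, up to sign, products of the $B_w$. Hence $L\cap\Z^n$ lies in the slow hyperplane. The property of containing a nonzero integer vector is $\widehat T$-invariant, so it holds almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $k=n$, the spectrum is simple and both assertions hold. If $k<n$, the second list is nonempty, has sum zero and does not contain $\lambda_1$. Hence $\lambda_2\ge0$. This excludes the hypothesis $\lambda_2<0$. It also gives $\lambda_2>\lambda_n$, because $\lambda_1>0$ forces $\lambda_n<0$.
\end{proof}

\subsection{Every convergent has the same exponent}
Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values.

\begin{Lem}\label{l:avoid}
There is $K$ such that, for all $B\in\GL_n(\R)$, all $\xi\in\PP$ and all $\delta>0$,
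\[
\ell_z\{v\in U:\dist(Bv,\xi)<\delta\,\sigma_2(B)/\sigma_1(B)\}\le K\delta .
\]
\end{Lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\xi^\perp$. Since $\Pi B$ differs from $B$ by a matrix of rank one, $\|\Pi B\|\ge\sigma_2(B)$. So there is a unit vector $e$ with $|\Pi Bv|\ge\sigma_2(B)\,|e\cdot v|$ for all $v$. Then
\[
\dist(Bv,\xi)=\frac{|\Pi Bv|}{|Bv|}\ge\frac{\sigma_2(B)}{\sigma_1(B)}\,\frac{|e\cdot v|}{|v|}\,.
\]
The set in question thus lies in the $\delta$-neighborhood of a hyperplane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:convergents}]
Let $c_m=B_m(x)e_j$ be the $j$th column. We claim that, almost surely,
\begin{equation}\label{e:rates}
\tfrac1m\log|c_m|\to\lambda_1,\qquad\tfrac1m\log\dist(x,c_m)\to\lambda_2-\lambda_1 .
\end{equation}

By positivity and the ergodic theorem, a fixed word with positive product $P$ occurs in the itinerary of $x$ with positive frequency. So for large $m$ we can write $B_m=B_{m'}PB'$, with $m'/m\to1$ and with $B'$ a nonnegative invertible integer matrix. All entries of $PB'e_j$ are at least $1$. Hence $\|B_{m'}\|\le|c_m|\le\|B_m\|$, which gives the first limit. The upper bound in the second limit then follows from (A3), since
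\[
\dist(x,c_m)\le\|B_m^\top|_{x^\perp}\|\,/\,|c_m| .
\]

For the lower bound, let $x$ first be distributed according to $\mu$. Put $G_i=B_{w_0}\cdots B_{w_{i-1}}$ and $m_i=|w_0|+\dots+|w_{i-1}|$. By \eqref{e:bounded} and Lemma~\ref{l:volumes}, the conditional law of $F^ix$ given $w_0,\dots,w_{i-1}$ is at most a fixed multiple of $\ell_z$. Fix $\varepsilon>0$. There are $O(e^{\varepsilon i/2})$ nonzero vectors $p\in\Z^n$ with $|p|\le e^{\varepsilon i/(2n)}$. Apply Lemma~\ref{l:avoid} with $B=G_i$, $\xi=G_ip$ and $\delta=e^{-\varepsilon i}$. The Borel--Cantelli lemma then shows that, almost surely, for all large $i$ and all these $p$,
\[
\dist(x,G_ip)\ge e^{-\varepsilon i}\,\sigma_2(G_i)/\sigma_1(G_i)=e^{-\varepsilon i+(\lambda_2-\lambda_1+o(1))m_i}.
\]

If $m_i\le m<m_{i+1}$, then $c_m=G_ip$ for a nonzero integer vector $p$ with
\[
\log|p|\le\sum_{m_i\le l<m_{i+1}}\log\|A(T^lx)\|=o(i).
\]
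Here we used the ergodic theorem, which also shows that $m_i/i$ has a finite positive limit. As $\varepsilon$ is arbitrary, the lower bound holds $\mu$-almost everywhere. Projective maps are bi-Lipschitz, so the set of $x$ for which it holds is $T$-invariant. It therefore has full $\nu$-measure, and \eqref{e:rates} is proved.

Since the direction of $c_m$ tends to $x=[1:\alpha]$, we have $q_m\asymp|c_m|$ and $|\alpha-p_m/q_m|\asymp\dist(x,c_m)$. This gives the stated limit, and Theorem~\ref{t:main} gives the strict inequality. By Dirichlet's theorem, every best approximation $(q,p)$ satisfies $|q\alpha-p|\le Kq^{-1/d}$, with $K$ depending only on the norm. For large $m$, no column of $B_m(x)$ satisfies this inequality.
\end{proof}

\section{Additional remarks}

\subsection{Finite memory and repeated exponents}
Some algorithms act on finitely many copies of the positive simplex, indexed by a state $s$. Choose matrices $\gamma_s\in\GL_n(\Z)$ that send these copies to subsimplices with disjoint interiors. Conjugating by the $\gamma_s$ gives a memoryless algorithm with the same exponents. So Theorems~\ref{t:main} and~\ref{t:structure} also cover algorithms with finitely many states.

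One example is the Rauzy--Veech--Zorich algorithm \cite{Zo} for exchanges of $n$ intervals in genus $g$. Its matrices preserve the kernel of the intersection form, on which the exponent $0$ occurs $n-2g$ times. Thus the case $k<n$ of Theorem~\ref{t:structure} does occur, and the simplicity assertion in Theorem~\ref{t:main} fails without some hypothesis such as $\lambda_2<0$.

\subsection{The space of lattices}
When $d=1$, the stabilizer in $\SL_n(\R)$ of a point of the quadric is trivial, and the sections of \cite{AS} lie in the space of lattices. When $d\ge2$, this stabilizer is $\SL_d(\R)$. One might still hope that a memoryless algorithm selects the bases met by the flow $\mathrm{diag}(e^{-dt},e^t,\dots,e^t)$ at its returns to a section in the space of lattices. By recurrence, the rescaled bases would then visit a compact set of matrices infinitely often. Infinitely many convergents would satisfy $|q\alpha-p|\le Kq^{-1/d}$ for a fixed $K$. Theorem~\ref{t:convergents} rules this out for tame positive algorithms.

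\subsection{The condition on boundaries}\label{ss:wild}
Condition (A4) was used only in Lemma~\ref{l:boundary}. Our theorems therefore hold for any algorithm that satisfies (A1)--(A3) and the conclusion of that lemma. They do not cover arbitrary measurable partitions, for which a single digit may depend on $x$ at arbitrarily fine scales. We leave open whether such an algorithm can have $\lambda_2=\dots=\lambda_{d+1}$ when $d\ge2$.

\end{document}
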